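\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Average}{\textsc{Average}}
\newcommand{\Center}{\textsc{Center}}
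\newcommand{\Recenter}{\textsc{Recenter}}

\title{Linear Programming in the Time of Least Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that solves any linear program with an $n\times d$ constraint matrix, $n\ge d$, to high accuracy in $\Ot(nd+d^\omega)$ time, where $\omega$ is the exponent of matrix multiplication. Up to logarithmic factors this is the best time known for dense least squares regression. It improves on the bound $\Ot(nd+d^{2.5})$ (van den Brand, Lee, Liu, Saranurak, Sidford, Song, Wang 2021). For $n=O(d)$ it is $\Ot(n^\omega)$ whatever the value of $\omega$, so the additional terms in the bounds of (Cohen, Lee, Song 2019) and (Jiang, Song, Weinstein, Zhang 2021) are not needed. We obtain the same running time for $\ell_1$ regression, and $\Ot(|V||E|+|V|^\omega)$ time for minimum cost flow with a constant number of commodities.

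The algorithm is a long-step interior point method that does not maintain an inverse. It halves the path parameter at every step and computes only polylogarithmically many preconditioners per step. We show that with a fixed preconditioner, centering reduces to a dissipative system of equations that has a solution of small $\ell_1$ norm, and that such a system can be solved to the required accuracy with $\Ot(n)$ operations on single rows. The outer loop follows the recent near-linear time flow algorithm of (Wice 2026). The inner solver replaces the graph structure used there by a bound on a spectral norm.
\end{abstract}

\section{Introduction}\label{sec:intro}

Given $A\in\R^{n\times d}$ with $n\ge d$, vectors $b\in\R^d$ and $c\in\R^n$, and capacities $u\in\R^n_{>0}$, the linear programming problem asks for
\begin{equation}\label{eq:lp}
\OPT=\min\{c^Tx : A^Tx=b,\ 0\le x\le u\}.
\end{equation}
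Maximum flow and minimum cost flow are the cases in which $A$ is the incidence matrix of a graph. Interior point methods (IPMs) solve \eqref{eq:lp} through a sequence of weighted least squares problems in $A$. One such problem takes $\Ot(nd+d^\omega)$ time \cite{CW13,CLMMPS15}. A basic question about IPMs is how much more the whole sequence has to cost.

We show that the overhead is polylogarithmic: \eqref{eq:lp} can be solved to high accuracy in $\Ot(nd+d^\omega)$ time. To our knowledge the best previous bounds were $\Ot(nd+d^{2.5})$ \cite{BLL21} and $n^{o(1)}(n^\omega+n^{2.5-\alpha/2}+n^{2+1/18})$ \cite{JSWZ21}, where $\alpha$ is the dual exponent of matrix multiplication. Since $\omega<2.372$ \cite{ADVXXZ25}, the improvement is polynomial whenever $n=d^{a}$ with $1<a<3/2$. For example, at $n=d^{4/3}$ the exponent drops from $2.5$ to $2.372$.

\subsection{Beyond Inverse Maintenance}

A classical IPM solves $\Ot(\sqrt n)$ linear systems \cite{Ren88}, and $\Ot(\sqrt d)$ suffice with a better barrier \cite{LS14}. There have been two ways to do better than paying for each of them in full.

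The first is to take longer steps. For maximum flow with small capacities, M\k{a}dry \cite{Mad13,Mad16} lengthened the steps by increasing the weights of congested edges. Liu and Sidford \cite{LS20} found better weights by solving an energy maximization problem, and so obtained an $|E|^{11/8+o(1)}U^{1/4}$ time algorithm for capacities at most $U$. Their broader proposal was that an IPM should call a subroutine stronger than a single linear solve, provided that the subroutine costs about as much as one. Their subroutine, and their bound on the cost of changing weights, are specific to graphs.

The second way is to keep the short steps and make each one cheap, by maintaining the inverse of the slowly changing Hessian. The fastest algorithms for general linear programs all do this \cite{Vai89,LS15,CLS19,Bra20,BLSS20,JSWZ21,BLL21}. The terms in their running times beyond $nd+d^\omega$ or $n^\omega$ come from the cost of the polynomially many steps. In particular, $\sqrt d$ steps that each apply a dense $d\times d$ matrix already take $d^{2.5}$ time.

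For flows the question is now settled. Chen et al.\ \cite{CKLPPS22} obtained almost-linear time, and Wice \cite{Wice26} obtained near-linear time with an IPM that halves the path parameter in each step and recenters using a static family of cuts. We carry the long-step approach over to arbitrary matrices. Our subroutine reduces the distance to the central path by a constant factor, starting from as far away as a halving of the path parameter can put us, and it costs about as much as one least squares problem.

\subsection{Our Results}

Running times count arithmetic operations, as explained in Section~\ref{sec:prelim}. Throughout, $W\ge2$ bounds the absolute value of every input number, $\delta\in(0,1)$ is the accuracy, $L=\log(nW/\delta)$, and $\Ot$ hides factors polylogarithmic in $n$ and $L$.

\begin{theorem}[Linear Programming]\label{thm:main}
There is a randomized algorithm that, given a feasible instance of \eqref{eq:lp}, runs in time $\Ot((nd+d^\omega)L)$ and with high probability returns $x$ with
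\[
0\le x\le u,\qquad \|A^Tx-b\|_1\le\delta,\qquad c^Tx\le\OPT+\delta .
\]
\end{theorem}

The term $nd$ is the size of a dense input. A polynomial improvement of the term $d^\omega$ would give a faster high-accuracy solver for dense square linear systems. The algorithm also produces dual solutions, which gives the following.

\begin{corollary}[Inequality Form and $\ell_1$ Regression]\label{cor:dual}
Each of the following can be done in time $\Ot((nd+d^\omega)L)$ with high probability.
\begin{enumerate}
\item If $\max\{b^Ty: Ay\le c,\ \|y\|_\infty\le W\}$ is feasible, find $y$ with $\|y\|_\infty\le W$ and $Ay\le c+\delta\one$ whose value is at least the optimum minus $\delta$.
\item Minimize $\|Ay-c\|_1$ over $\|y\|_\infty\le W$ to additive error $\delta$.
\end{enumerate}
\end{corollary}

Flow problems with two or more commodities are as hard as general linear programs \cite{Itai78,DKZ22}, and the single-commodity algorithms do not apply to them. We obtain a faster algorithm for these as well.

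\begin{corollary}[Multicommodity Flow]\label{cor:mcf}
Fix $k$. Given a feasible instance of minimum cost $k$-commodity flow on a directed graph $(V,E)$, one can find in time $\Ot((|V||E|+|V|^\omega)L)$, with high probability, flows that obey the capacities, meet the demands up to total error $\delta$, and cost at most $\delta$ more than the optimum.
\end{corollary}

Van den Brand and Zhang \cite{BZ23} gave the bound $\Ot(\sqrt{|E|}\,|V|^{\omega-1/2})$ for fixed $k$. Corollary~\ref{cor:mcf} is polynomially faster when $|E|=|V|^a$ with $1<a<2\omega-3$. All three results follow from Theorem~\ref{thm:saddle} in Section~\ref{sec:solve}.

\subsection{Previous Work}

We discuss only the work closest to ours, and omit the dependence on $L$.

\textbf{General Linear Programs:} Lee and Sidford \cite{LS15} obtained $\Ot((\nnz(A)+d^2)\sqrt d)$ time. Cohen, Lee and Song \cite{CLS19} obtained $n^{o(1)}(n^\omega+n^{2.5-\alpha/2}+n^{2+1/6})$, van den Brand \cite{Bra20} made this deterministic, and \cite{JSWZ21} replaced $1/6$ by $1/18$. For tall matrices, \cite{BLSS20} obtained $\Ot(nd+d^3)$ and \cite{BLL21} obtained $\Ot(nd+d^{2.5})$. Replacing a dense step by a sparse random one goes back to \cite{CLS19}. Finding the coordinates that have moved, by sketching over dyadic time windows, is a technique of \cite{BLSS20}. We use both ideas.

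\textbf{Flows:} The closest earlier work is that of Wice \cite{Wice26}, and we take several ideas from it. These are the symmetric measure of distance to the central path and its behavior under halving; the observation that this distance bounds the $\ell_1$ norm of the required move, so that one fixed coordinate system serves an entire centering call; the step back towards the starting point; and the addition to the potential of the error in stored tangents. His inner solver is an accelerated coordinate method with a nonlinear mirror map. It relies on coordinates that come from a congestion approximator, in which the constraint matrix has columns of $\ell_1$ norm at most $2$ and polylogarithmically many nonzeros per row. For a general matrix we only have coordinates in which the constraint matrix is dense and has bounded spectral norm. What is new here is a formulation of centering, and an algorithm for it, that need nothing more.

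\textbf{First-Order Methods:} Our inner solver is a form of mirror descent with the hyperbolic entropy \cite{GHS20}. It is related to sampling methods for matrix games \cite{GK95,CJST19}, but their known guarantees do not give $\Ot(n)$ row operations at the relative accuracy of about $1/n$ that we need. Our parametrization of the centrality condition is the Chen--Harker--Kanzow--Smale smoothing \cite{CH93,Kan96}. Operator splitting with a fixed matrix has been used inside an IPM in \cite{LMYZ21}, with polynomial dependence on $1/\delta$.

\subsection{Paper Organization}

Section~\ref{sec:prelim} fixes notation and states two tools, and Section~\ref{sec:overview} outlines the method. Section~\ref{sec:setup} describes the central path and the preconditioner. Section~\ref{sec:algo} states the guarantee of the inner solver (Lemma~\ref{lem:average}) and derives our results from it. Section~\ref{sec:average} proves Lemma~\ref{lem:average}, and Section~\ref{sec:open} lists open problems. Appendix~\ref{app:proofs} has the proofs for Section~\ref{sec:setup}, and Appendix~\ref{app:sampler} constructs a sampling data structure.

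\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation}
Products, quotients and scalar functions of vectors are taken entrywise, and $\one$ is the all-ones vector. For a vector $s$ we write $S=\mathrm{diag}(s)$. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the spectral norm of a matrix. Logarithms are natural unless a base is shown. By adding zero rows to $A$ we may assume that $n$ is at least $d$ and at least any fixed constant. \emph{With high probability} means with probability at least $1-(nL)^{-c_0}$, for a constant $c_0$ of our choice.

\paragraph{Model of computation}
We count operations on real numbers, including comparisons, square roots, exponentials, logarithms and drawing a uniform element of $[0,1]$. A Poisson variable of mean $\lambda$ can then be drawn in expected time $O(1+\lambda)$. We let $\omega\ge2$ be any number such that $d\times d$ matrices can be multiplied in $\Ot(d^\omega)$ operations. Positive definite matrices can be inverted within the same bound.

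\paragraph{Row sampling}
We use the following standard consequence of fast leverage score estimation and the matrix Chernoff bound.

\begin{lemma}[\cite{CLMMPS15,Tro12}]\label{lem:rows}
Let $\tilde A\in\R^{m\times d}$ have rank $d$ and rows $\tilde a_i$, with $m=O(n)$. In time $\Ot(nd+d^\omega)$ one can compute $p_1,\dots,p_m\in[0,1]$ with the following property. If each $i$ is put in a set $\cI$ independently with probability $p_i$, then with high probability $|\cI|=\Ot(d)$ and
\[
\tfrac12\tilde A^T\tilde A\preceq \sum_{i\in\cI}\frac{\tilde a_i\tilde a_i^T}{p_i}\preceq2\tilde A^T\tilde A .
\]
\end{lemma}

\paragraph{Structured matrices}
The matrices we work with have $O(n)$ rows and columns, and are never written out.

\begin{definition}[Structured matrices and maps]
A matrix is \emph{structured} if it is given as $B_0+UY^T$, where $U$ and $Y$ have $O(d)$ columns and $B_0$ has $O(1)$ nonzeros in each row and column. A map $V:\R^D\to\R^D$ is \emph{structured} if it is given as $V(w)=z_0+B\chi(w)$, where $B$ is structured with $O(D)$ columns, $\chi(0)=0$, and changing one coordinate of $w$ changes $O(1)$ coordinates of $\chi(w)$, which can be computed in $O(1)$ time.
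\end{definition}

The transpose of a structured matrix is structured, and so is a block matrix with $O(1)$ structured blocks. Appendix~\ref{app:sampler} proves the next lemma by a standard sketching argument.

\begin{lemma}[Implicit vectors]\label{lem:sampler}
Let $B$ be structured with $D$ rows and $O(D)$ columns, let $z_0\in\R^D$, and let $K\ge1$ and $\kappa\in(0,1)$. After $O(Dd)$ preprocessing, one can maintain $z=z_0+Ba$, starting from $a=0$, under the following operations.
\begin{enumerate}
\item Change one coordinate of $a$, or read one coordinate of $z$, in time $O(d)$.
\item $\textsc{Heavy}(\tau)$: list all $i$ with $|z_i|\ge\tau$, in time $O(d(1+\|z\|^2/\tau^2))$.
\item $\textsc{Sample}(\lambda)$: draw independent $N_i\sim\mathrm{Poisson}(\lambda z_i^2)$ for all $i$ and list the nonzero ones, in expected time $O(d(1+\lambda\|z\|^2))$.
\end{enumerate}
These bounds omit factors polylogarithmic in $DK/\kappa$. The operations may depend on earlier answers. If there are at most $K$ calls of types 2 and 3, then the run can be coupled with an ideal run, in which all answers are as specified, so that the two agree and the time bounds apply except with probability $\kappa$.
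\end{lemma}

\section{Overview of Approach}\label{sec:overview}

We follow the central path of the logarithmic barrier for a program with $m=O(n)$ inequalities. Suppose that we are near the path and halve the parameter $\mu$. Relative to its current value, a single slack may now have to change by a factor of order $m$. This is the reason that standard methods take short steps, and that \cite{Mad16,LS20} reweight the barrier. However, the relative changes of all primal and dual variables have $\ell_1$ norm $O(m)$. We make no attempt to control individual coordinates and use only this bound.

We first choose coordinates for the space of relative changes in the slacks. These are the columns of a matrix $M$ with $\|M\|=O(1)$, in which the required change has a representation of $\ell_1$ norm $O(m)$. The orthogonal projection onto the space would do, since it maps the change to itself. It is too expensive to compute when $n\gg d$, so we build $M$ from a sample of $\Ot(d)$ rows. This is the only place where we use fast matrix multiplication.

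Next we write the conditions for being on the central path as a system $V(w)=0$, with a solution $w^*$ of $\ell_1$ norm $\Ot(m)$. We find a matrix $G$ of bounded norm such that
\begin{equation}\label{eq:dissipative}
\ip{GV(w)}{w-w^*}\ \ge\ \|V(w)\|^2+h(w)\qquad\text{for all }w,
\end{equation}
where $h(w)\ge0$ measures the distance to the central path. Both $V$ and $G$ involve $M$ and $M^T$ but never their product, which we cannot afford to compute. We arrange this by keeping unconstrained copies of the primal and dual variables in $w$.

To see why \eqref{eq:dissipative} helps, consider the flow $\dot\theta=-GV(w)$ with $w=\sinh\theta$, started at $\theta=0$. The potential $\sum_i\cosh\theta_i-\ip{w^*}{\theta}$ decreases at rate at least $\|V\|^2+h$. It starts at $O(m)$ and is never below $-\Ot(m)$. Hence $\sum_i\cosh\theta_i$, $\int\|V\|^2$ and $\int h$ all stay $\Ot(m)$, and $\|\theta\|_\infty=O(\log m)$. After polylogarithmic time the average of $h$ is much smaller than $m$. The average of $GV$ is $-\theta$ divided by the elapsed time, so it is small in \emph{every} coordinate. This is what allows us to extract a strictly feasible point.

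A stable discretization of this flow takes $\Ot(m)$ steps, and we can spend only $\Ot(d)$ time on an average step. We save work in two ways. First, we replace $V$ by a sparse unbiased estimate, in which coordinate $j$ is sampled at a rate proportional to $1+V_j^2$. Every coordinate of the estimate then has small variance, however large $V_j$ is, so the bound on $\|G\|$ controls the noise in every coordinate of $\theta$. Second, we evaluate $V$ at a stored copy of $w$. Coordinate $i$ of the copy is refreshed at a rate proportional to $\cosh\theta_i$, and also whenever $\theta_i$ has moved noticeably. The term $\|V\|^2$ in \eqref{eq:dissipative} absorbs the error from using stale values, and it also pays for the samples and for the search for coordinates that have moved. In total there are $\Ot(m)$ operations, each costing $\Ot(d)$.

\section{Interior Point Method Setup}\label{sec:setup}

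The lemmas of this section are proved in Appendix~\ref{app:proofs}.

\subsection{The Central Path}

We solve a saddle point problem that contains all our applications. Fix a constant $k$. Partition $\{1,\dots,n\}$ into $n'$ blocks of size at most $k$, and let $E\in\{0,1\}^{n\times n'}$ be the matrix whose columns are their indicator vectors. Given $u\in\R_{>0}^{n'}$ and $R>0$, let $\cK=\{x\in\R^n_{\ge0}:E^Tx\le u\}$. For $x\in\cK$ and $\|y\|_\infty\le R$ define
\[
\varphi(x)=c^Tx+R\|A^Tx-b\|_1,\qquad
\psi(y)=b^Ty-\sum_{\text{blocks }B}u_B\max\Big\{0,\max_{i\in B}(Ay-c)_i\Big\}.
\]
These are the maximum over $y$ and the minimum over $x$ of $c^Tx+y^T(b-A^Tx)$, so $\psi(y)\le\varphi(x)$. Our goal is to make $\varphi(x)-\psi(y)\le\delta$. When $k=1$, the set $\cK$ is the box in \eqref{eq:lp}.

Let $m=n+n'+2d$, and define two affine subspaces of $\R^m$:
\begin{align*}
\cX&=\big\{(x^{(1)},x^{(2)},x^{(3)},x^{(4)}):\ E^Tx^{(1)}+x^{(2)}=u,\ \ A^Tx^{(1)}+x^{(3)}-x^{(4)}=b\big\},\\
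\cS&=\big\{(c-Ay+E\gamma,\ \gamma,\ R\one-y,\ R\one+y):\ y\in\R^d,\ \gamma\in\R^{n'}\big\}.
\end{align*}
A vector $s\in\cS$ determines $y$ and $\gamma$. For $x\in\cX$ and $s\in\cS$,
\[
x^Ts=\big[c^Tx^{(1)}+R\one^T(x^{(3)}+x^{(4)})\big]-\big[b^Ty-u^T\gamma\big].
\]
It follows that if $\cL$ is the linear space parallel to $\cS$, then differences of points of $\cX$ are orthogonal to $\cL$. By counting dimensions, $\cX$ is a translate of $\cL^\perp$. It also follows that if $x,s\ge0$, then $x^{(1)}\in\cK$, $\|y\|_\infty\le R$, and
\begin{equation}\label{eq:gap}
\varphi(x^{(1)})-\psi(y)\le x^Ts .
\end{equation}

\begin{lemma}[Initial point]\label{lem:init}
In time $O(nd)$ one can compute $\mu_0\le\poly(nW)$ and positive vectors $x^\circ\in\cX$ and $s^\circ\in\cS$ with $\|\one-x^\circ s^\circ/\mu_0\|\le1/4$.
\end{lemma}

Since both spaces contain positive vectors, for each $\mu>0$ there is a unique pair of positive vectors $x_\mu\in\cX$ and $s_\mu\in\cS$ with $x_\mu s_\mu=\mu\one$ \cite{Wri97}. These pairs form the central path.

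\subsection{Distance to the Central Path}

The algorithm keeps only a positive vector $s\in\cS$. Following \cite{Wice26}, we measure its distance to the path by
\[
J_\mu(s)=\sum_{i=1}^m j\big(s_i/s_{\mu,i}\big),\qquad\text{where } j(r)=r+\frac1r-2 .
\]
We cannot compute $J_\mu$, but we can estimate the Newton decrement. Let $\cL_s=S^{-1}\cL$, let $\Pi_s$ be the orthogonal projection onto $\cL_s$, and put $\nu_\mu(s)=\|\Pi_s(\one-sx^\circ/\mu)\|$.

\begin{lemma}\label{lem:distance}
Let $s\in\cS$ be positive, and write $J=J_\mu(s)$, $\nu=\nu_\mu(s)$, $s^*=s_\mu/s$ and $x^*=1/s^*$.
\begin{enumerate}
\item The function $j$ is convex on $(0,\infty)$. We have $j(r)\le1/2$ exactly when $r\in[1/2,2]$, and $j(rr')\le2j(r)+2j(r')+j(r)j(r')$ for all $r,r'>0$.
\item $\|s^*-\one\|_1+\|x^*-\one\|_1\le J+2\sqrt{mJ}$.
\item Both $\|s^*-\one\|^2$ and $\|x^*-\one\|^2$ are at most $J(J+2)$.
\item If $J\le1$ then $\nu^2\le3J$. If $\nu^2\le1/2$ then $J\le4\nu^2$.
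\end{enumerate}
\end{lemma}

\subsection{Following the Central Path}

A progress step changes only $\mu$.

\begin{lemma}\label{lem:halve}
If $J_\mu(s)\le1/2$ then $J_{\mu/2}(s)\le4m$.
\end{lemma}

It therefore suffices to be able to halve $J_\mu(s)$ whenever it is at most $4m$.

\subsection{Preconditioning}

The next lemma supplies the coordinates in which we do so.

\begin{lemma}[Preconditioner]\label{lem:precond}
Given a positive $s\in\R^m$, in time $\Ot(nd+d^\omega)$ one can compute a random structured matrix $M\in\R^{m\times N}$, with $N\le2m$ and columns in $\cL_s$, such that the following holds. For each fixed $q\in\cL_s$ there is a random vector $v$ with $\E\|v\|_1\le3k\|q\|_1$ such that, with high probability, $\|M\|\le\sqrt2$ and $Mv=q$.

In the same time one can estimate $\|\Pi_sg\|^2$ within a factor of $2$, for a given $g\in\R^m$, with high probability.
\end{lemma}

\section{Linear Programming in Time $\Ot(nd+d^\omega)$}\label{sec:algo}

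\subsection{Solving Dissipative Systems}

Our main technical lemma does not mention linear programming. It is proved in Section~\ref{sec:average}.

\begin{lemma}[Algorithm \Average]\label{lem:average}
Let $G\in\R^{D\times D}$ be a structured matrix, $V:\R^D\to\R^D$ a structured map, and $\kappa\in(0,1/100]$. The algorithm $\Average(G,V,\kappa)$ runs in time $Dd\cdot\poly(\log D,1/\kappa)$. It either reports failure or returns the mean of a sequence $w^0,\dots,w^{K-1}\in\R^D$.

Suppose that $\|G\|\le3$, and that \eqref{eq:dissipative} holds for some $w^*$ with $\|w^*\|_1\le D/\kappa$ and some function $h\ge0$. Then with probability at least $1-5\kappa$ the algorithm does not fail and
\[
\Big\|\frac1K\sum_{t<K}GV(w^t)\Big\|_\infty\le\kappa,\qquad \frac1K\sum_{t<K}h(w^t)\le\kappa D .
\]
\end{lemma}

The algorithm is given neither $w^*$ nor $h$.

\subsection{Centering with a Fixed Preconditioner}

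Fix a positive $s\in\cS$, a parameter $\mu$, a scale $\sigma>0$, and a matrix $M$ from Lemma~\ref{lem:precond}. The unknown is $w=(p,q,v)\in\R^m\times\R^m\times\R^N$, of dimension $D=2m+N\in[2m,4m]$. We think of $\one+\sigma p$ and $\one+\sigma q$ as rescaled primal and dual variables, although they need not be positive.

Let $X(z)=(z+\sqrt{z^2+4})/2$ be the positive solution of $X-1/X=z$. To each $w$ we attach the positive vectors
\[
\tilde x(w)=X\big(\sigma(p-q)\big),\qquad \tilde s(w)=1/\tilde x(w).
\]
They satisfy $\tilde x-\tilde s=\sigma(p-q)$. Define $V=(V_1,V_2,V_3)$ and $G$ by
\begin{equation}\label{eq:VG}
\begin{aligned}
V_1(w)&=Mv-q,\\
V_2(w)&=M^T\Big(p+\frac{\one-sx^\circ/\mu}{\sigma}\Big),\\
V_3(w)&=p-\frac{\tilde x(w)-\one}{\sigma}=q-\frac{\tilde s(w)-\one}{\sigma},
\end{aligned}
\qquad\qquad
G=\begin{pmatrix} I& M& I\\ -I&0&I\\ M^T&-I&0\end{pmatrix}.
\end{equation}
The three parts of $V$ measure dual feasibility, primal feasibility and centrality. The matrix $G$ is structured. So is $V$, with $\chi(w)=(w,V_3(w))$, and $V(0)$ can be computed in time $O(nd)$. If $\|M\|\le\sqrt2$, then the squared norms of the nine blocks of $G$ sum to at most $9$, so $\|G\|\le3$.

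\begin{lemma}[Dissipation identity]\label{lem:identity}
Let $s^*=s_\mu/s$ and $x^*=1/s^*$, and suppose that $Mv^*=s^*-\one$. Put $w^*=(x^*-\one,\,s^*-\one,\,v^*)/\sigma$. Then for all $w$,
\[
\ip{GV(w)}{w-w^*}=\|V(w)\|^2+h(w),\qquad\text{where } h(w)=\frac1{\sigma^2}\sum_{i=1}^m j\big(\tilde s_i(w)/s_i^*\big).
\]
\end{lemma}

\begin{proof}
We first check that $V(w^*)=0$. Clearly $V_1(w^*)=0$. Since $x^*=sx_\mu/\mu$, the vector $x^*-sx^\circ/\mu=S(x_\mu-x^\circ)/\mu$ is orthogonal to $\cL_s$, so $V_2(w^*)=0$. Finally $\tilde x(w^*)=X(x^*-1/x^*)=x^*$, so $V_3(w^*)=0$.

Write $w-w^*=(\Delta p,\Delta q,\Delta v)$, and let $\Delta x=(\tilde x(w)-x^*)/\sigma$ and $\Delta s=(\tilde s(w)-s^*)/\sigma$. Subtracting $V(w^*)=0$ from \eqref{eq:VG} gives
\[
V_1=M\Delta v-\Delta q,\qquad V_2=M^T\Delta p,\qquad V_3=\Delta p-\Delta x=\Delta q-\Delta s .
\]
Therefore
\begin{align*}
\ip{GV}{w-w^*}&=\ip{V_1+MV_2+V_3}{\Delta p}+\ip{V_3-V_1}{\Delta q}+\ip{M^TV_1-V_2}{\Delta v}\\
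&=\|V_1\|^2+\|V_2\|^2+\ip{V_1}{\Delta p}-\ip{V_2}{\Delta v}+\ip{V_3}{\Delta p+\Delta q}\\
&=\|V_1\|^2+\|V_2\|^2-\ip{\Delta p}{\Delta q}+\ip{V_3}{\Delta p+\Delta q}\\
&=\|V_1\|^2+\|V_2\|^2+\|V_3\|^2-\ip{\Delta p-V_3}{\Delta q-V_3}\\
&=\|V\|^2-\ip{\Delta x}{\Delta s}.
\end{align*}
As $\tilde x_i\tilde s_i=x_i^*s_i^*=1$, we have $-(\tilde x_i-x_i^*)(\tilde s_i-s_i^*)=j(\tilde s_i/s_i^*)$. Hence $-\ip{\Delta x}{\Delta s}=h(w)$.
\end{proof}

\begin{algorithm}[h]
\caption{$\Center(s,\mu,\sigma,\kappa)$. Halves the bound $\sigma^2m$ on $J_\mu(s)$.}
Compute $M$ by Lemma~\ref{lem:precond}, and define $V$ and $G$ by \eqref{eq:VG}.\\
$\bar w=(\bar p,\bar q,\bar v)\leftarrow\Average(G,V,\kappa)$.\\
$\hat s\leftarrow\one+\sigma M\big(\bar v+V_2(\bar w)\big)$.\\
$s'\leftarrow s\cdot\big(\tfrac1{20}\one+\tfrac{19}{20}\hat s\big)$.\\
Return $s'$ if it is positive and no subroutine failed. Otherwise report failure.
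\end{algorithm}

\begin{lemma}[Algorithm \Center]\label{lem:center}
Let $s\in\cS$ be positive, $\sigma\in(0,2]$ and $\kappa\in[1/n,1/100]$. Then $\Center(s,\mu,\sigma,\kappa)$ runs in time $\Ot(nd+d^\omega)\cdot\poly(1/\kappa)$, and any vector $s'$ it returns is positive and lies in $\cS$. If $J_\mu(s)\le\sigma^2m$, then with probability $1-O(\kappa)$ it returns $s'$ with $J_\mu(s')\le\sigma^2m/2$.
\end{lemma}

\begin{proof}
The running time follows from Lemmas~\ref{lem:precond} and \ref{lem:average}. The columns of $M$ lie in $S^{-1}\cL$, so $s'-s\in\cL$ and $s'\in\cS$.

Assume $J_\mu(s)\le\sigma^2m$. By Lemma~\ref{lem:distance}(2),
\[
\|s^*-\one\|_1+\|x^*-\one\|_1\le(\sigma^2+2\sigma)m\le4\sigma m .
\]
The vector $s^*-\one=S^{-1}(s_\mu-s)$ lies in $\cL_s$ and does not depend on $M$. By Lemma~\ref{lem:precond} and Markov's inequality, with probability $1-O(\kappa)$ we have $\|M\|\le\sqrt2$ and $Mv^*=s^*-\one$ for some $v^*$ with $\|v^*\|_1\le\sigma m/\kappa$. In that case the vector $w^*$ of Lemma~\ref{lem:identity} has $\|w^*\|_1\le4m+m/\kappa\le D/\kappa$. So Lemma~\ref{lem:average} applies, and we may assume that its conclusions hold.

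Let $\bar s=\frac1K\sum_t\tilde s(w^t)$, a positive vector used only in the analysis. The first block of $GV(w)$ is
\[
V_1+MV_2+V_3=M\big(v+V_2(w)\big)-\frac{\tilde s(w)-\one}{\sigma}.
\]
Since $V_2$ is affine, the mean of this block over the $w^t$ is $(\hat s-\bar s)/\sigma$. Hence $\|\hat s-\bar s\|_\infty\le\sigma\kappa$.

Put $r=\frac1{20}\one+\frac{19}{20}\bar s\ge\frac1{20}\one$. By convexity of $j$ and the bound on the mean of $h$,
\[
\sum_ij(r_i/s_i^*)\le\frac{J_\mu(s)}{20}+\frac{\sigma^2}K\sum_th(w^t)\le\Big(\frac1{20}+4\kappa\Big)\sigma^2m .
\]
Moreover $s'_i/s_i=r_i(1+\eps_i)$ with $|\eps_i|\le20\sigma\kappa\le1/2$. Thus $s'$ is positive, and $j(1+\eps_i)=\eps_i^2/(1+\eps_i)\le800\sigma^2\kappa^2\le1$. Now $s'_i/s_{\mu,i}=(r_i/s_i^*)(1+\eps_i)$, so Lemma~\ref{lem:distance}(1) gives
\[
J_\mu(s')\le3\sum_ij(r_i/s_i^*)+2\sum_ij(1+\eps_i)\le\Big(\frac3{20}+12\kappa+1600\kappa^2\Big)\sigma^2m\le\frac{\sigma^2m}2 .\qedhere
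\]
\end{proof}

After logarithmically many calls we are close enough to the path to check the result, which lets us amplify the success probability.

\begin{lemma}[Algorithm \Recenter]\label{lem:recenter}
Let $s\in\cS$ be positive with $J_\mu(s)\le\beta\le4m$. There is an algorithm $\Recenter(s,\mu,\beta)$ that runs in time $\Ot(nd+d^\omega)$ and with high probability returns a positive $s'\in\cS$ with $J_\mu(s')\le\beta/(8m)$.
\end{lemma}

\begin{proof}
Let $\beta'=\beta/(8m)\le1/2$ and $I=\lceil\log_2(384m)\rceil$. A \emph{trial} starts from $s$ and calls \Center{} $I$ times in succession, with $\sigma^2=2^{-i}\beta/m$ for $i=0,\dots,I-1$, and with $\kappa$ a small constant multiple of $1/I$. By Lemma~\ref{lem:center}, with probability at least $1/2$ it ends with $s'$ satisfying $J_\mu(s')\le\beta'/48$. At the end of a trial we estimate $\nu_\mu(s')^2$ within a factor of $2$ by Lemma~\ref{lem:precond}, and accept $s'$ if the estimate is at most $\beta'/8$.

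Suppose the estimate is correct, and apply Lemma~\ref{lem:distance}(4). If $J_\mu(s')\le\beta'/48$, the estimate is at most $6J_\mu(s')\le\beta'/8$ and we accept. If we accept, then $\nu_\mu(s')^2\le\beta'/4$ and so $J_\mu(s')\le\beta'$. We run $O(\log(nL))$ independent trials and return the first accepted vector.
\end{proof}

\subsection{Full Algorithm and Analysis}\label{sec:solve}

\begin{algorithm}[h]
\caption{$\textsc{Solve}(A,b,c,E,u,R,\delta)$. Returns $x$ and $y$ with $\varphi(x)-\psi(y)\le\delta$.}\label{alg:solve}
$(s,\mu)\leftarrow(s^\circ,\mu_0)$ from Lemma~\ref{lem:init}, \ $\beta\leftarrow1/2$, \ $\eps\leftarrow\delta/(16ndW^3)$.\\
\While{$\mu>\delta/(4m)$}{
$\mu\leftarrow\mu/2$, \ $s\leftarrow\Recenter(s,\mu,4m)$.
}
\While{$\beta>\eps^2$}{
$s\leftarrow\Recenter(s,\mu,\beta)$, \ $\beta\leftarrow\beta/(8m)$.
}
Return $x=\mu/\big((1+2\eps)s^{(1)}\big)$, where $s^{(1)}$ is the first block of $s$, and the $y$ determined by $s$.
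\end{algorithm}

\begin{theorem}[Saddle Point Problem]\label{thm:saddle}
Fix the bound $k$ on the block size. Suppose that $R$ and all entries of $A,b,c,u$ are at most $W$ in absolute value. Algorithm~\ref{alg:solve} runs in time $\Ot((nd+d^\omega)L)$, and with high probability returns $x\in\cK$ and $y$ with $\|y\|_\infty\le R$ such that $\varphi(x)-\psi(y)\le\delta$.
\end{theorem}

\begin{proof}
There are $O(L)$ calls to \Recenter, which gives the running time. With high probability they all succeed. Initially $\nu_\mu(s)\le1/4$, so $J_\mu(s)\le1/4$ by Lemma~\ref{lem:distance}(4). By Lemmas~\ref{lem:halve} and \ref{lem:recenter}, the first loop maintains $J_\mu(s)\le1/2$ and the second maintains $J_\mu(s)\le\beta$. At the end $J_\mu(s)\le\eps^2$ and $\mu\le\delta/(4m)$.

Lemma~\ref{lem:distance}(1) gives $s\le2s_\mu$. Applying \eqref{eq:gap} to $x_\mu$ and $s$, we get $\|y\|_\infty\le R$ and
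\[
\varphi(x_\mu^{(1)})-\psi(y)\le x_\mu^Ts\le2m\mu\le\delta/2 .
\]
Lemma~\ref{lem:distance}(3) gives $\|s_\mu/s-\one\|_\infty\le2\eps$. Since $\mu/s=x_\mu\cdot(s_\mu/s)$, it follows that $(1-4\eps)x_\mu^{(1)}\le x\le x_\mu^{(1)}$. So $x\in\cK$ and $\|x-x_\mu^{(1)}\|_1\le4\eps nW$. The function $\varphi$ is $2dW^2$-Lipschitz in the $\ell_1$ norm, so $\varphi(x)\le\varphi(x_\mu^{(1)})+8\eps ndW^3=\varphi(x_\mu^{(1)})+\delta/2$.
\end{proof}

In the following applications we enlarge $W$ to $\poly(nW/\delta)$, which changes $L$ by a constant factor.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:mcf}]
Consider $\OPT=\min\{c^Tx:A^Tx=b,\ x\in\cK\}$, and apply Theorem~\ref{thm:saddle} with $R=(2nW^2+1)/\delta$. An optimal solution has $\varphi$-value $\OPT$, so $\varphi(x)\le\psi(y)+\delta\le\OPT+\delta$. This gives $c^Tx\le\OPT+\delta$. Since $|c^Tx|\le nW^2$ on $\cK$, it also gives $R\|A^Tx-b\|_1\le2nW^2+\delta$, and hence $\|A^Tx-b\|_1\le\delta$.

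Theorem~\ref{thm:main} is the case $k=1$. For Corollary~\ref{cor:mcf}, let $A$ be block diagonal with $k$ copies of the incidence matrix, so that $n=k|E|$ and $d=k|V|$. The $k$ variables of an edge form one block, whose bound is the capacity of the edge.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dual}]
Take $k=1$ and $R=W$. The returned $y$ maximizes $\psi$ over $\|y\|_\infty\le W$ up to additive error $\delta$.

For the first part, set every $u_i=(2dW^2+1)/\delta$. At feasible points $\psi(y)=b^Ty$, so the returned $y$ has $b^Ty\ge\psi(y)\ge\OPT-\delta$, where $\OPT$ is now the maximum in question. Since $|b^Ty|\le dW^2$ on the box, each constraint is violated by at most $(2dW^2+\delta)/u_i\le\delta$. For the second part, set $u=2\cdot\one$ and $b=A^T\one$. Then $\psi(y)=\one^Tc-\|Ay-c\|_1$.
\end{proof}

\section{Efficient Averaging via Lazy Mirror Descent}\label{sec:average}

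In this section we prove Lemma~\ref{lem:average}. We use the parameters
\begin{gather*}
\Lambda=D/\kappa,\qquad \ell=\log(4\Lambda),\qquad \Gamma=20\Lambda\ell/\kappa,\qquad T=6\ell/\kappa^3,\\
K=\lceil3000\,\Gamma T\rceil,\qquad \eta=T/K,\qquad C=300\,T\Gamma/\Lambda,\qquad \tau=1/(2+2\log_2K).
\end{gather*}
Thus $\|w^*\|_1\le\Lambda$ and $\eta\Gamma\le1/3000$. The quantities $\Lambda,\Gamma,K$ are at most $D\cdot\poly(\log D,1/\kappa)$, and $\ell,T,C,1/\tau$ are at most $\poly(\log D,1/\kappa)$.

The algorithm keeps a vector $\theta^t$ implicitly and a stored copy $\bar\theta$ explicitly. To \emph{refresh} coordinate $i$ is to set $\bar\theta_i$ to the current value of $\theta_i$.

\begin{algorithm}[h]
\caption{$\Average(G,V,\kappa)$.}\label{alg:average}
$\theta^0\leftarrow0$, \ $\bar\theta\leftarrow0$.\\
\For{$t=0,1,\dots,K$}{
If $\sum_i\cosh\bar\theta_i>\Gamma$, report failure. Otherwise, if $t=K$, return $\frac1K\sum_{t'<K}w^{t'}$.\label{line:check}\\
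Refresh each $i$ independently with probability $1-\exp(-3000\,\eta\cosh\bar\theta_i)$.\label{line:random}\\
$w^t\leftarrow\sinh\bar\theta$, \ $V^t\leftarrow V(w^t)$.\\
Draw independent $N_j\sim\mathrm{Poisson}\big(C\eta(1+(V^t_j)^2)\big)$, and set $a_j\leftarrow\dfrac{N_jV^t_j}{C(1+(V^t_j)^2)}$.\label{line:sample}\\
$\theta^{t+1}\leftarrow\theta^t-Ga$.\label{line:step}\\
For each $l\ge0$ with $2^l\mid t+1$, refresh all $i$ with $|\theta_i^{t+1}-\theta_i^{t+1-2^l}|\ge\tau$.\label{line:forced}
}
\end{algorithm}

We first analyze Algorithm~\ref{alg:average} as written, under the hypotheses of Lemma~\ref{lem:average}, and then implement it. Write $F^t=GV^t$. Since $\E a=\eta V^t$ in line~\ref{line:sample}, we have
\[
\theta^{t+1}=\theta^t-\eta F^t-\xi^t,\qquad \xi^t=G(a-\eta V^t),
\]
where $\xi^t$ has conditional mean zero.

\begin{lemma}[The stored copy is close]\label{lem:lag}
At the start of iteration $t$ we have $\|\theta^t-\bar\theta\|_\infty\le1$.
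\end{lemma}

\begin{proof}
Fix $i$, and let $t_0\le t$ be the last time at which $\bar\theta_i$ was set, so that $\bar\theta_i=\theta_i^{t_0}$. Split $[t_0,t]$ into intervals of the form $[(r-1)2^l,r2^l]$, with at most two of each length. Line~\ref{line:forced} examined each of these intervals after time $t_0$ and did not refresh $i$. So $\theta_i$ changed by less than $\tau$ across each, and there are at most $1/\tau$ of them.
\end{proof}

\begin{lemma}[The noise is small]\label{lem:noise}
Conditioned on the history before line~\ref{line:sample}, we have $\E\exp(\pm\xi_i^t)\le\exp(9\eta/C)$ for every $i$, and $\E\|\xi^t\|^2\le9D\eta/C$.
\end{lemma}

\begin{proof}
Let $\lambda_j=\E N_j$ and $g_j=V_j^t/(C(1+(V_j^t)^2))$. Then $|g_j|\le1/(2C)$ and $\mathrm{Var}(a_j)=\lambda_jg_j^2\le\eta/C$. The second claim follows from $\|G\|\le3$. For the first, we have $\xi_i^t=\sum_jG_{ij}g_j(N_j-\lambda_j)$ with $|G_{ij}g_j|\le1$. Using $e^z\le1+z+z^2$ for $|z|\le1$,
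\[
\log\E e^{\pm\xi_i^t}=\sum_j\lambda_j\big(e^{\pm G_{ij}g_j}-1\mp G_{ij}g_j\big)\le\sum_jG_{ij}^2\lambda_jg_j^2\le\frac{9\eta}C .\qedhere
\]
\end{proof}

Let $\cB_i=\cosh\theta_i-\cosh\bar\theta_i-(\theta_i-\bar\theta_i)\sinh\bar\theta_i\ge0$ be the error of the tangent to $\cosh$ at the stored value. Our potential is
\[
\Phi=\sum_i\big(\cosh\theta_i+\cB_i\big)-\ip{w^*}{\theta}+\Lambda\ell ,
\]
and $\Phi_t$ is its value at the start of iteration $t$. For $z=\|\theta\|_\infty$ we have $\frac12\sum_i\cosh\theta_i-\ip{w^*}\theta\ge e^z/4-\Lambda z\ge-\Lambda\ell$. Hence
\begin{equation}\label{eq:phi}
\Phi\ge\frac12\sum_i\cosh\theta_i,\qquad\text{and}\qquad\Phi_0=D+\Lambda\ell\le2\Lambda\ell .
\end{equation}

\begin{lemma}[One iteration]\label{lem:drift}
If the algorithm does not stop in line~\ref{line:check} of iteration $t$, then conditioned on the history up to that point,
\[
\E\Big[\Phi_{t+1}+\eta\Big(\tfrac12\|V^t\|^2+h(w^t)\Big)\Big]\le\Phi_t+\frac\Lambda K .
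\]
\end{lemma}

\begin{proof}
We write $\theta,V,F$ for $\theta^t,V^t,F^t$, and use repeatedly that $\cosh$ changes by a factor of at most $e$ on an interval of length $1$. Let $\zeta=\sinh\theta-\sinh\bar\theta$ at the start of the iteration.

\emph{Line~\ref{line:random}.} By Lemma~\ref{lem:lag} and Taylor's theorem,
\[
|\zeta_i|\le e\,|\theta_i-\bar\theta_i|\cosh\bar\theta_i,\qquad \cB_i\ge\frac{(\theta_i-\bar\theta_i)^2\cosh\bar\theta_i}{2e}.
\]
So $\zeta_i^2\le2e^3\cB_i\cosh\bar\theta_i\le41\,\cB_i\cosh\bar\theta_i$. Refreshing $i$ lowers $\Phi$ by $\cB_i$. Since $3000\,\eta\cosh\bar\theta_i\le1$, this happens with probability at least $1500\,\eta\cosh\bar\theta_i$. Thus line~\ref{line:random} lowers $\Phi$ in expectation by at least $36\eta\|\zeta\|^2$.

\emph{Line~\ref{line:step}.} Condition on the outcome of line~\ref{line:random}, and let $\zeta'=\sinh\theta-w^t$. Each $\zeta_i'$ is either $\zeta_i$ or $0$, so $\|\zeta'\|\le\|\zeta\|$. By line~\ref{line:check} and Lemma~\ref{lem:lag}, both $\sum_i\cosh\theta_i$ and $\|w^t\|_1$ are at most $e\Gamma$. Inequality \eqref{eq:dissipative} gives $\|V\|^2\le3\|V\|\,\|w^t-w^*\|$. Hence $\|F\|\le3\|V\|\le9(e\Gamma+\Lambda)\le36\Gamma$, and so $\|\eta F\|_\infty\le1$. By Lemma~\ref{lem:noise} and $e^z\le1+z+z^2$,
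\begin{align*}
\E\cosh\theta_i^{t+1}&\le e^{9\eta/C}\cosh(\theta_i-\eta F_i)\le\cosh(\theta_i-\eta F_i)+\frac{18\eta}C\cdot e\cosh\theta_i\\
&\le\cosh\theta_i-\eta F_i\sinh\theta_i+\Big(\eta^2F_i^2+\frac{50\eta}C\Big)\cosh\theta_i .
\end{align*}
With $\bar\theta$ fixed, $\Phi$ equals $2\sum_i\cosh\theta_i-\ip{w^t+w^*}\theta$ plus a constant. Also $2\sinh\theta-w^t-w^*=(w^t-w^*)+2\zeta'$. So the expected change of $\Phi$ in line~\ref{line:step} is at most
\[
-\eta\ip F{w^t-w^*}-2\eta\ip F{\zeta'}+2e\Gamma\eta^2\|F\|^2+\frac{100e\,\Gamma\eta}C .
\]
By \eqref{eq:dissipative} the first term is at most $-\eta(\|V\|^2+h(w^t))$. The second is at most $6\eta\|V\|\|\zeta\|\le\eta\|V\|^2/4+36\eta\|\zeta\|^2$. The third is at most $18e\Gamma\eta^2\|V\|^2\le\eta\|V\|^2/4$. The fourth is at most $300\,\Gamma\eta/C=\Lambda/K$.

\emph{Line~\ref{line:forced}} cannot increase $\Phi$. Adding the contributions of the three lines proves the lemma.
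\end{proof}

Let $t_*\le K$ be the iteration in which the algorithm stops, and set $V^t,F^t,\xi^t$ to zero for $t\ge t_*$. Summing Lemma~\ref{lem:drift} and using \eqref{eq:phi}, we obtain
\begin{equation}\label{eq:total}
\E\Big[\Phi_{t_*}+\eta\sum_{t<t_*}\Big(\tfrac12\|V^t\|^2+h(w^t)\Big)\Big]\le3\Lambda\ell .
\end{equation}
Every term inside the expectation is nonnegative. This one inequality controls both the accuracy and the running time.

\begin{lemma}[Accuracy]\label{lem:accuracy}
With probability at least $1-3\kappa$, Algorithm~\ref{alg:average} does not fail and both bounds of Lemma~\ref{lem:average} hold.
\end{lemma}

\begin{proof}
If the algorithm fails, then $\Phi_{t_*}\ge\Gamma/(2e)$ by Lemma~\ref{lem:lag} and \eqref{eq:phi}. By \eqref{eq:total} this has probability at most $6e\Lambda\ell/\Gamma\le\kappa$. Also by \eqref{eq:total}, we have $\eta\sum_th(w^t)\le3\Lambda\ell/\kappa$ except with probability $\kappa$. Let $\Xi=\sum_t\xi^t$. Lemma~\ref{lem:noise} gives $\E e^{\pm\Xi_i}\le e^{9T/C}\le e$, so $\|\Xi\|_\infty\le2\ell$ except with probability $2eDe^{-2\ell}\le\kappa$.

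Suppose that none of these three events occurs. Since $\eta K=T$,
\[
\frac1K\sum_th(w^t)\le\frac{3\Lambda\ell}{\kappa T}\le\kappa D .
\]
The test in line~\ref{line:check} passed at $t=K$, so $\|\theta^K\|_\infty\le\log(2e\Gamma)\le4\ell$. Here we used $\Gamma\le20\Lambda^3$. Finally $\eta\sum_tF^t=-\theta^K-\Xi$, and therefore $\|\frac1K\sum_tF^t\|_\infty\le6\ell/T\le\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:average}]
It remains to implement Algorithm~\ref{alg:average}. In this proof $\Ot$ hides factors $\poly(\log D,1/\kappa)$.

We keep $\Ot(1)$ copies of the data structure of Lemma~\ref{lem:sampler}, with total failure probability $\kappa$. One holds $V(\sinh\bar\theta)$ and one holds $\theta^t$. For each $l\le\log_2K$, one more holds the change in $\theta$ since the last multiple of $2^l$. It answers the query in line~\ref{line:forced} by $\textsc{Heavy}(\tau)$, and is then reset by undoing its updates. We also keep the numbers $\cosh\bar\theta_i$ in a balanced tree of partial sums.

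Line~\ref{line:check} reads the root of this tree. Line~\ref{line:random} draws a Poisson number of indices, with mean $3000\,\eta\sum_i\cosh\bar\theta_i\le1$, each with probability proportional to $\cosh\bar\theta_i$, and then refreshes them. In line~\ref{line:sample}, the counts $N_j$ are the sum of the output of $\textsc{Sample}(C\eta)$ and the counts from $\mathrm{Poisson}(C\eta D)$ uniformly random indices. Each nonzero $a_j$ and each refresh causes $\Ot(1)$ reads and updates, costing $\Ot(d)$. We compute the mean of the $w^t$ by recording the times at which each coordinate changes.

The number of refreshes in line~\ref{line:forced} for a given $l$ is at most $\|\theta^{t+1}-\theta^{t+1-2^l}\|^2/\tau^2$. So the expected running time, up to the first failure of a data structure, is at most $\Ot(d)$ times
\begin{equation}\label{eq:work}
D+K+C\eta\sum_t\big(D+\E\|V^t\|^2\big)+\frac1{\tau^2}\sum_l\sum_{r}\E\big\|\theta^{r2^l}-\theta^{(r-1)2^l}\big\|^2 ,
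\end{equation}
where $r$ ranges over $1\le r\le K/2^l$ and $\theta^t$ is held constant after $t_*$. By \eqref{eq:total} we have $\eta\sum_t\E\|V^t\|^2\le6\Lambda\ell$, so the first three terms are $\Ot(D)$. For the last, consider a window $t_1\le t<t_2$. The Cauchy--Schwarz inequality, the orthogonality of martingale increments and Lemma~\ref{lem:noise} give
\[
\E\|\theta^{t_2}-\theta^{t_1}\|^2\le2\,\E\Big\|\eta\sum_tF^t\Big\|^2+2\,\E\Big\|\sum_t\xi^t\Big\|^2\le18\,T\eta\sum_t\E\|V^t\|^2+\frac{18D\eta(t_2-t_1)}C ,
\]
where the sums are over the window. For each $l$ the windows are disjoint, so together they contribute at most $108\,T\Lambda\ell+18DT/C=\Ot(D)$. Hence \eqref{eq:work} is $\Ot(D)$.

We stop the algorithm and report failure as soon as its running time exceeds $1/\kappa$ times this bound on the expectation. The time is then $\Ot(Dd)$ on every input. Under the hypotheses of the lemma, the probability of being stopped before a data structure has failed is at most $\kappa$. Together with Lemma~\ref{lem:accuracy} and the failure probability of the data structures, the total is at most $5\kappa$.
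\end{proof}

\section{Potential Simplifications and Open Problems}\label{sec:open}

When $n=O(d)$ the algorithm is simpler. One can take $M=\Pi_s$, so that $v^*=s^*-\one$, and store $V$, $G$ and $\theta$ explicitly. Each sample or refresh then adds $O(1)$ columns to a stored vector in time $O(n)$. Neither row sampling nor sketching is needed, and the algorithm consists of $\Ot(L)$ projection matrices and $\Ot(n^2L)$ further operations.

Several questions remain. We have not optimized the logarithmic factors, and we have not analyzed the precision that the arithmetic operations require. We do not know whether the algorithm can be made deterministic. For sparse matrices least squares takes $\Ot(\nnz(A)+d^\omega)$ time, whereas each of our $\Ot(n)$ row operations costs $\Ot(d)$ even if the row is sparse. It would be very interesting to close this gap, or to show that it cannot be closed. Finally, our inner solver takes $\Ot(n)$ sequential steps. It therefore leaves open whether the number of rounds of linear system solves can be brought polynomially below $\sqrt d$ for general linear programs.

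\appendix

\section{Missing Proofs}\label{app:proofs}

\subsection{Proof of Lemma~\ref{lem:init}}

For each block $B$ and each $i\in B$, set $x_i^{(1)}=x_B^{(2)}=u_B/(|B|+1)$. Let $g=b-A^Tx^{(1)}$, and put
\[
\mu_0=1+4\|cx^{(1)}\|+4R\|g\|,\qquad x^{(3)}=\frac{\mu_0}R\one+\frac g2,\qquad x^{(4)}=\frac{\mu_0}R\one-\frac g2 .
\]
This defines $x^\circ\in\cX$, and $\mu_0\le\poly(nW)$. Let $s^\circ\in\cS$ be given by $y=0$ and $\gamma=\mu_0/x^{(2)}$. Then
\[
x^\circ s^\circ-\mu_0\one=\big(cx^{(1)},\ 0,\ Rg/2,\ -Rg/2\big),
\]
which has norm at most $\mu_0/4$. In particular every product $x_i^\circ s_i^\circ$ is positive. The first two blocks of $x^\circ$ and the last two blocks of $s^\circ$ are positive by construction, so both vectors are positive. \qed

\subsection{Proof of Lemma~\ref{lem:distance}}

The first two claims of part 1 are immediate. For the third, note that $j(r)=4\sinh^2(\frac12\log r)$, and that
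\[
\sinh^2(z+z')\le2\sinh^2z\cosh^2z'+2\cosh^2z\sinh^2z'=2\sinh^2z+2\sinh^2z'+4\sinh^2z\sinh^2z' .
\]

For part 2, we have $|r-1|+|1/r-1|=|r-1/r|=\sqrt{j(r)^2+4j(r)}\le j(r)+2\sqrt{j(r)}$. Sum this over the coordinates of $s^*$, use $j(r)=j(1/r)$, and apply the Cauchy--Schwarz inequality.

For part 3, we have $(r-1)^2=r\,j(r)\le j(r)(j(r)+2)$. Sum this over the coordinates of $s^*$ or of $x^*$.

For part 4, the vector $x^*-sx^\circ/\mu=S(x_\mu-x^\circ)/\mu$ is orthogonal to $\cL_s$, so $\nu=\|\Pi_s(\one-x^*)\|$. Part 3 gives $\nu^2\le J(J+2)$, which is at most $3J$ when $J\le1$. Conversely, $j(r)=(r-1)(1-1/r)$ and $s^*-\one\in\cL_s$. Therefore
\[
J=\ip{s^*-\one}{\one-x^*}=\ip{s^*-\one}{\Pi_s(\one-x^*)}\le\nu\sqrt{J(J+2)} .
\]
Thus $J\le\nu^2(J+2)$, and $J\le4\nu^2$ when $\nu^2\le1/2$. \qed

\subsection{Proof of Lemma~\ref{lem:halve}}

Let $r=s_{\mu/2}/s_\mu$. Expanding $(x_\mu-x_{\mu/2})^T(s_\mu-s_{\mu/2})=0$ and dividing by $\mu$ gives $\sum_i\big(r_i+\frac1{2r_i}\big)=\frac{3m}2$. Hence $\sum_i(r_i+1/r_i)\le3m$. By Lemma~\ref{lem:distance}(1), each $s_i$ is within a factor of $2$ of $s_{\mu,i}$. So $J_{\mu/2}(s)+2m\le2\sum_i(r_i+1/r_i)\le6m$. \qed

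\subsection{Proof of Lemma~\ref{lem:precond}}

The space $\cL_s$ is spanned by the columns of
\[
A_\gamma=S^{-1}\begin{pmatrix}E\\I\\0\\0\end{pmatrix}\in\R^{m\times n'}\qquad\text{and}\qquad A_y=S^{-1}\begin{pmatrix}-A\\0\\-I\\I\end{pmatrix}\in\R^{m\times d}.
\]
The columns of $A_\gamma$ have disjoint supports of size at most $k+1$. Let $P$ be $A_\gamma$ with its columns scaled to unit length, and compute $\tilde A=(I-PP^T)A_y$ in time $O(nd)$. The last $2d$ rows of $\tilde A$ are those of $A_y$, so $\tilde A$ has rank $d$. The space $\cL_s$ is the orthogonal sum of the ranges of $P$ and $\tilde A$.

Apply Lemma~\ref{lem:rows} to $\tilde A$. Let $\tilde A_\cI$ consist of the sampled rows, and set
\[
H=\sum_{i\in\cI}\frac{\tilde a_i\tilde a_i^T}{p_i},\qquad Z=H^{-1}\tilde A_\cI^T,\qquad M=\begin{pmatrix}P&\tilde AZ\end{pmatrix}.
\]
We report failure if $\cI$ is larger than Lemma~\ref{lem:rows} allows or if $H$ is singular. Otherwise we compute $H^{-1}$ and $Z$ in time $\Ot(d^\omega)$. We do not form the product $\tilde AZ$. The matrix $M=\begin{pmatrix}P&0\end{pmatrix}+\tilde A\begin{pmatrix}0&Z\end{pmatrix}$ is structured, and it has $n'+|\cI|\le2m$ columns, all in $\cL_s$.

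Assume the conclusion of Lemma~\ref{lem:rows}. Since $p_i\le1$ we have $\tilde A_\cI^T\tilde A_\cI\preceq H$, and so
\[
Z^T\tilde A^T\tilde AZ\preceq2Z^THZ=2\tilde A_\cI H^{-1}\tilde A_\cI^T\preceq2I .
\]
The two parts of $M$ have orthogonal ranges and $\|P\|=1$. Hence $\|M\|\le\sqrt2$.

Given $q\in\cL_s$, write $\tilde q=(I-PP^T)q=\tilde Ay$ for some $y\in\R^d$. Define $v=(P^Tq,\ v')$, where $v'_i=\tilde q_i/p_i$ for $i\in\cI$. Then
\[
Zv'=H^{-1}\sum_{i\in\cI}\frac{\tilde a_i\tilde a_i^Ty}{p_i}=y,
\]
so $Mv=PP^Tq+\tilde q=q$. Each row of $P$ has at most one nonzero entry, of magnitude at most $1$, so $\|P^Tq\|_1\le\|q\|_1$. The matrix $I-PP^T$ is an orthogonal projection that is block diagonal with blocks of size at most $k+1$, so $\|\tilde q\|_1\le\sqrt{k+1}\,\|q\|_1$. Since $\E\|v'\|_1\le\|\tilde q\|_1$, we get $\E\|v\|_1\le(1+\sqrt{k+1})\|q\|_1\le3k\|q\|_1$.

Finally, $\|\Pi_sg\|^2=\|P^Tg\|^2+g^T\tilde A(\tilde A^T\tilde A)^{-1}\tilde A^Tg$. Replacing $\tilde A^T\tilde A$ by $H$ changes this by a factor of at most $2$, and the result can be evaluated in time $O(nd)$. \qed

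\section{Sampling from Implicit Vectors}\label{app:sampler}

We prove Lemma~\ref{lem:sampler}. Write $B=B_0+UY^T$. We store $f=z_0+B_0a\in\R^D$ and $g=Y^Ta\in\R^{O(d)}$, so that $z=f+Ug$. A coordinate of $z$ can be read in time $O(d)$.

\paragraph{The sketch}
Build a balanced binary tree of height $H=O(\log D)$, with $H\ge1$, whose leaves are the coordinates. Identify each node with the set $I$ of leaves below it. Let $\Omega\in\R^{r\times D}$ have independent uniform entries $\pm1/\sqrt r$, where $r=O(H^2\log(DK/\kappa))$. Let $\Omega_I$ denote the columns of $\Omega$ indexed by $I$, and let $U_I$, $f_I$, $z_I$ denote the corresponding rows. At each node we store $\Omega_IU_I$ and $\Omega_If_I$. Each is the sum of the values at the two children, so preprocessing takes time $O(Ddr)$. Changing one coordinate of $a$ takes time $O(d+rH)$. For any node we can compute
\[
\rho_I=\|\Omega_If_I+\Omega_IU_Ig\|^2=\|\Omega_Iz_I\|^2
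\]
in time $O(dr)$.

Call $\Omega$ \emph{accurate for $z$} if $(1-\eps)\|z_I\|^2\le\rho_I\le(1+\eps)\|z_I\|^2$ for every node $I$, where $\eps=1/(10H)$. By the Johnson--Lindenstrauss lemma \cite{Ach03}, for any fixed $z$ this fails with probability at most $\kappa/K$. We first describe the queries assuming that $\Omega$ is accurate for the current $z$.

\paragraph{The operation \textsc{Heavy}}
Starting at the root, visit the children of each visited node that has $\rho_I\ge\tau^2/2$. At each visited leaf, read $z_i$ and report $i$ if $|z_i|\ge\tau$. Every such $i$ is reached, because all its ancestors have $\|z_I\|\ge\tau$. The nodes at one depth are disjoint, so only $O(\|z\|^2/\tau^2)$ of them pass the test. This gives the stated time.

\paragraph{The operation \textsc{Sample}}
Draw a Poisson number of proposals, with mean $2\lambda\rho_{\mathrm{root}}$. Each proposal walks from the root to a leaf, choosing between two children with probabilities proportional to their values $\rho_I$. The probability $\pi_i$ of reaching leaf $i$ is the product of the probabilities along the path, so we know it once we arrive. By accuracy,
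\[
\rho_{\mathrm{root}}\,\pi_i\ge(1-\eps)\Big(\frac{1-\eps}{1+\eps}\Big)^Hz_i^2\ge\frac{z_i^2}2 .
\]
We read $z_i$ and accept the proposal with probability $z_i^2/(2\rho_{\mathrm{root}}\pi_i)\le1$. By Poisson thinning, the numbers of accepted proposals at the leaves are independent, and the number at leaf $i$ has law exactly $\mathrm{Poisson}(\lambda z_i^2)$. The expected number of proposals is $O(\lambda\|z\|^2)$, and each takes time $O(drH)$.

\paragraph{Adaptivity}
Whenever $\Omega$ is accurate for the current $z$, the law of the answer is the specified one and does not depend on $\Omega$. Draw an ideal run independently of $\Omega$. We can then couple the real run with it so that the two agree until the first query at which $\Omega$ is inaccurate for the vector $z$ of the ideal run. The ideal run makes at most $K$ queries, at vectors independent of $\Omega$. By a union bound, such a query occurs with probability at most $\kappa$. \qed

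\end{document}
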